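\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,textwidth=6.18in,textheight=8.8in,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,lmodern,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}\newcommand{\I}{\mathcal I}\newcommand{\N}{\mathcal N}\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\tr}{tr}
\newcommand{\stage}[1]{\par\smallskip\noindent\emph{#1.}\enspace}
\begin{document}
\title[Prescribed determinant and prime entries]{Integral matrices with prescribed determinant and prime entries}
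\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for \(n\times n\) matrices with prime entries and a fixed nonzero determinant, for every \(n\ge3\). This case of a conjecture of Nevo and Sarnak includes a cubic equation in nine primes. Any nonzero value of the characteristic polynomial at an integer may be prescribed in place of the determinant. The formula comes from an inverse theorem with polynomial bounds: a sum over \(\SL_n(\Z)\) of a product of arbitrary bounded functions of the rows is small unless each function correlates with a progression. The inverse theorem is false for \(n=2\).
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
How often does a \(3\times3\) matrix of primes have determinant \(4\)? There are about \((T/\log T)^9\) matrices of primes up to \(T\), and their determinants spread over a range of length about \(T^3\). We prove that the resulting guess \(T^6/(\log T)^9\) is correct up to a product of local densities. The equation is very sparse. Two typical rows determine the third up to boundedly many choices, so no row is left to sum over. What has to be shown is that rows tied together so rigidly still behave independently.

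\subsection{The counting problem}
Integral matrices with a prescribed determinant were counted by Duke, Rudnick and Sarnak \cite{DRS}. Those with a prescribed characteristic polynomial were counted by Eskin, Mozes and Shah \cite{EMS} in the irreducible case, and by Luo, Song and Zeng \cite{LSZ} in general. The dynamical methods behind these results see an entry through its size and its residue classes. They do not detect whether it is prime. Here we prescribe one value of the characteristic polynomial,
\begin{equation}\label{eq}
 \det(X-\lambda I_n)=k,\qquad \lambda,k\in\Z,\quad k\ne0,
\end{equation}
and require every entry of \(X=(x_{ab})\) to be prime.

For \(t\in\R\) let \(\omega_t\) be surface measure on the smooth part of \(\{\det=t\}\subset M_n(\R)\), divided by \(|\nabla\det|\). The local densities of \eqref{eq} in units are
\[
 \sigma_p=\lim_{j\to\infty}\frac{p^j}{\varphi(p^j)^{n^2}}\,
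 \#\{X\bmod p^j:\ p\nmid x_{ab}\text{ for all }a,b,\ \det(X-\lambda I_n)\equiv k\}.
\]
Put \(\mathfrak S=\prod_p\sigma_p\). Let \(\vartheta(m)=\log|m|\) if \(|m|\) is prime, and \(\vartheta(m)=0\) otherwise. An \emph{entry box} is a product \(\I\subseteq[-1,1]^{n\times n}\) of intervals.

\begin{thm}[Prime matrices]\label{main}
Fix \(n\ge3\), \(\lambda\in\Z\) and \(k\ne0\). For every entry box \(\I\) and every \(A>0\),
\begin{equation}\label{weighted}
 \sum_{\substack{X\in M_n(\Z)\cap T\I\\ \det(X-\lambda I_n)=k}}\ \prod_{a,b}\vartheta(x_{ab})
 =\mathfrak S\,\omega_0(\I)\,T^{n^2-n}+O\!\left(\frac{T^{n^2-n}}{(\log T)^A}\right).
\end{equation}
If \(\Omega\subset M_n(\R)\) is a bounded Borel set with \(\omega_0(\partial\Omega)=0\), then the number of solutions \(X\in T\Omega\) of \eqref{eq} with every \(|x_{ab}|\) prime is
\begin{equation}\label{unweighted}
 \big(\mathfrak S\,\omega_0(\Omega)+o(1)\big)\,\frac{T^{n^2-n}}{(\log T)^{n^2}}.
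\end{equation}
The product \(\mathfrak S\) converges absolutely. It is positive exactly when \eqref{eq} is soluble with all entries in \(\Z_p^\times\) for every \(p\). For \(\lambda=0\) this happens exactly when \(2^{n-1}\mid k\).
\end{thm}

One may take for \(\Omega\) the cube \([0,1]^{n\times n}\) or the unit ball of any norm, and in both cases \(\omega_0(\Omega)>0\). With \(\lambda=0\) and a norm ball, \eqref{unweighted} is the asymptotic conjectured by Nevo and Sarnak \cite[(1.4)]{NS} for the product of the entries.

\subsection{Arbitrary weights on the rows}
The only special property of the primes that we use is their distribution in arithmetic progressions. Put \(B_T=\Z^n\cap[-T,T]^n\). A \emph{convex progression} is the intersection of a convex subset of \(\R^n\) with a coset of a subgroup of \(\Z^n\). For a finitely supported \(f:\Z^n\to\C\) define
\[
 \|f\|_*=\sup_{P}\Big|\sum_{x\in P}f(x)\Big|,
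\]
where \(P\) runs over convex progressions. We call \(f\) \emph{\(1\)-bounded} if \(|f|\le1\).

\begin{thm}[Inverse theorem for the determinant]\label{inverse}
For every \(n\ge3\) there is \(c>0\) with the following property. Let \(k\ne0\), \(T\ge1\) and \(1/T\le\eta\le1\). Let \(f_1,\ldots,f_n\) be \(1\)-bounded functions supported in \(B_T\), and suppose that \(\|f_i\|_*\le\eta T^n\) for at least one \(i\). Then
\begin{equation}\label{inverseform}
 \sum_{\det(x_1,\ldots,x_n)=k}f_1(x_1)\cdots f_n(x_n)\ \ll_{n,k}\ \eta^c\,T^{n^2-n}.
\end{equation}
\end{thm}

The other \(n-1\) functions are completely arbitrary. Thus the only interactions between the rows are the archimedean and congruence ones. There is no loss of \(\log T\) in \eqref{inverseform}, and a power saving in the hypothesis gives a power saving in the conclusion.

\subsection{Consequences and examples}
\begin{cor}[Weights on the entries]\label{entries}
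Let \(n\ge3\), \(k\ne0\) and \(1/T\le\eta\le1\). Let \(u_{ab}:\Z\to\C\) be \(1\)-bounded. Suppose that one of these functions has sum at most \(\eta T\) in modulus over every arithmetic progression in \([-T,T]\). Then
\[
 \sum_{\substack{\det X=k\\ |x_{ab}|\le T}}\ \prod_{a,b}u_{ab}(x_{ab})\ll_{n,k}\eta^cT^{n^2-n}.
\]
\end{cor}

For instance, the product of the M\"obius function over any nonempty set of entries has sum \(O_A(T^{n^2-n}(\log T)^{-A})\) on \(\SL_n(\Z)\). As another instance, suppose that \(\#(\mathcal A\cap P)=\alpha\#P+O(\eta T)\) for every progression \(P\subseteq[-T,T]\). Then a proportion \(\alpha^{n^2}+O(\eta^c)\) of the matrices in the sum have all their entries in \(\mathcal A\).

\begin{example}[Nine primes with determinant four]
Take \(n=3\), \(\lambda=0\), \(k=4\). For odd \(p\), normalize the first row and column to consist of ones. Exactly \(p^3-3p^2+5p-5\) of the \((p-1)^4\) resulting matrices with nonzero entries modulo \(p\) are singular, and scaling a row makes the nonzero determinants equally likely. At \(2\), the Schur complement of \(x_{11}\) is uniform on \(2M_2(\Z_2)\), which gives \(\sigma_2=3\). The number of matrices of positive primes up to \(T\) with determinant \(4\) is therefore asymptotic to
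\[
 3\prod_{p>2}\Big(1-\frac{p^3-p^2-p-1}{(p-1)^5}\Big)\ \omega_0\big([0,1]^{3\times3}\big)\,\frac{T^6}{(\log T)^9}.
\]
\end{example}

\begin{example}[Failure in dimension two]
Let \(f_1(x)=\exp(2\pi i\sqrt2\,x_1)\) on the square \(1\le x_1,x_2\le T/2\), and zero elsewhere. Summing along horizontal lines gives \(\|f_1\|_*\ll T^{3/2}\). A vector \(y\in B_T\) with \(y_1>T/2\) satisfies \(\det(x,y)=1\) for at most one \(x\) in the square. Put \(f_2(y)=\overline{f_1(x)}\) when this \(x\) exists, and \(f_2(y)=0\) in all other cases. Every primitive \(x\) in the square with \(x_2<x_1\) has such a partner \(y\). So the sum in \eqref{inverseform} is \(\gg T^2\), and Theorem~\ref{inverse} fails for \(n=2\).
\end{example}

\subsection{Earlier results and strategy of proof}
Bourgain, Gamburd and Sarnak \cite{BGS} conjectured a local--global principle for prime points on orbits, and produced almost primes with the affine sieve. For matrices of fixed determinant, Nevo and Sarnak \cite[Theorems 1.1 and 1.2]{NS} proved an upper bound of the conjectured order, and a lower bound of that order for almost primes. They also showed that prime matrices are Zariski dense for \(n\ge3\) exactly when \(2^{n-1}\mid k\) \cite[Theorem 1.4]{NS}. That proof applies Vinogradov's method to one row. As they remark, it gives a lower bound with a smaller power of \(T\) than the conjectured one. Horesh and Nevo \cite{HN} obtained Zariski density on further orbits.

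Kotsovolis and Woo \cite{KW} count integral matrices whose determinant is prime, and Holmin \cite{Hol} counts matrices of fixed determinant with primitive rows. The theorems of Birch \cite{Birch} and of Cook and Magyar \cite{CM} do not apply to \eqref{eq}, since the singular locus of the determinant has codimension four.

We do not treat prime entries with the whole characteristic polynomial prescribed, and we say nothing about prime matrices for \(n=2\). The constant in \eqref{weighted} is ineffective because of the Siegel--Walfisz theorem.

Passing to the quotient by one row lowers the dimension, so the heart of the matter is \(n=3\). There the bases of \(\Z^3\) in a box form something close to a Latin square. If it were the table of an abelian group, the characters of the group would be counterexamples to Theorem~\ref{inverse}. Gowers and Long \cite{GL} measure closeness to a group by the number of pairs of rectangles with equal labels; see also \cite{EMM} for quasirandom Latin squares. We show that for the table of bases this number is smaller than for a group by a power. This alone does not bound a trilinear form. It does bound it on average for a random weight whose values are pairwise uncorrelated.

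The random weight comes from geometry. Three long vectors of determinant one are almost coplanar, so they lie in a thin slab. The lattice points of a slab lie in the image of a small box under some \(\gamma\in\SL_3(\Z)\). The original sum is thereby dominated by an average of sums over one small box, with the weights \(z\mapsto f_3(z\gamma)\).

Both the rectangle count and the pair correlations follow from one estimate, proved in Section~\ref{third}: the position of the third row is equidistributed even when the other two carry arbitrary weights. This is a bilinear form with Kloosterman fractions, related to those of Duke, Friedlander and Iwaniec \cite{DFI}, and it sits exactly at the P\'olya--Vinogradov threshold. We plant a prime factor in the modulus with a Tur\'an--Kubilius weight, as in K\'atai's argument \cite{Katai}, and remove it by Heath-Brown's \(q\)-analogue of van der Corput's method \cite{HB}. Section~\ref{rect} counts rectangles, Section~\ref{local} proves the case \(n=3\), and Section~\ref{higher} deduces Theorem~\ref{inverse}. Section~\ref{primes} replaces the primes by a sieve model, as is done for linear equations in \cite{TT}, and identifies the constant.

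Throughout, vectors are rows, \(|\cdot|\) is the Euclidean norm, and \(\|\cdot\|\) is the maximum modulus of an entry. We write \(e(t)=\exp(2\pi it)\), \(\Gamma=\SL_n(\Z)\) and \(\G_N=\{\gamma\in\Gamma:\|\gamma\|\le N\}\). Implied constants, and constants called \(C\), may depend on \(n\).

\section{Completing a frame}\label{frames}
We use the following standard facts \cite{Cassels}. A lattice of rank \(m\) and covolume \(D\) has a basis with \(|b_1|\le\cdots\le|b_m|\), whose lengths are comparable to the successive minima and have product \(\asymp D\). The \(j\)th coordinate of a vector \(v\) in this basis is \(O(|v|/|b_j|)\). In particular, if the lattice has \(m\) independent vectors of length \(O(N)\), each of its translates has \(O(N^m/D)\) points in any ball of radius \(O(N)\).

For a frame \(W=(x_1,\ldots,x_{n-1})\), define \(\nu(W)\) by \(\det(W,x)=\nu(W)\cdot x\). An integral frame is \emph{primitive} if \(\nu(W)\) is a primitive vector. It is then a basis of \(\nu(W)^\perp\cap\Z^n\), a lattice of covolume \(|\nu(W)|\).

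\begin{lem}[Completions]\label{completions}
Let \(n\ge3\) and \(N\ge1\). A primitive frame \(W\in B_N^{\,n-1}\) has \(O(r(W))\) completions in \(\G_N\), where \(r(W)=N^{n-1}/|\nu(W)|\). For \(\sigma>0\), and for any set \(E\) of at most \(\epsilon N^{n^2-n}\) such frames,
\begin{equation}\label{thin}
 \sum_{|\nu(W)|\le\sigma N^{n-1}}r(W)\ll\sigma^{1/(n-1)}N^{n^2-n},\qquad
 \sum_{W\in E}r(W)\ll\epsilon^{1/n}N^{n^2-n}.
\end{equation}
In particular \(\#\G_N\ll N^{n^2-n}\).
\end{lem}
\begin{proof}
The completions form a translate of the lattice spanned by \(W\), which gives the first assertion. Put \(m=n-1\) and fix a primitive \(\nu\) that occurs. In a reduced basis of \(\nu^\perp\cap\Z^n\), a frame with \(\nu(W)=\nu\) is an integral \(m\times m\) matrix of determinant \(\pm1\). Its \(j\)th column is \(O(N_j)\), where \(N_j=N/|b_j|\gg1\) and \(\prod_jN_j\asymp N^m/|\nu|\). Once the other columns are chosen, the first satisfies one of two nontrivial linear equations. This saves a factor \(N_1\gg(N^m/|\nu|)^{1/m}\), so there are \(O((N^m/|\nu|)^{m-1/m})\) frames. The first sum is therefore
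\[
 \ll\sum_{0<|\nu|\le\sigma N^m}(N^m/|\nu|)^{\,n-1/m}\ll\sigma^{1/m}N^{mn}.
\]
Splitting at \(|\nu|=\sigma N^m\) bounds the second by \((\sigma^{1/m}+\epsilon/\sigma)N^{mn}\). Take \(\sigma=\epsilon^{m/n}\). Finally, \(|\nu(W)|\ll N^m\) always holds.
\end{proof}

The integral matrices of determinant \(k\) form finitely many cosets \(\Gamma M\), one for each row lattice of index \(|k|\). Applying the lemma on each coset gives, for \(E\subseteq B_N\) with \(\#E\le\epsilon N^n\) and any \(i\),
\begin{equation}\label{onerow}
 \#\{X\in M_n(\Z):\det X=k,\ \|X\|\le N,\ \text{row }i\text{ lies in }E\}\ll_k\epsilon^{1/n}N^{n^2-n}.
\end{equation}

\begin{lem}[Small determinants]\label{smalldet}
Among the integral \(m\times m\) matrices with entries in \([-N,N]\), the proportion with \(|\det|\le\sigma N^m\) is \(O_m(\sigma^{1/m}+1/N)\).
\end{lem}
\begin{proof}
Let \(D_0=1,D_1,\ldots,D_m\) be the leading principal minors. For some \(j\) we have \(|D_j|\le\sigma^{j/m}N^j\) and \(|D_{j-1}|\ge\sigma^{(j-1)/m}N^{j-1}\). Given the other entries, the \((j,j)\) entry then lies in an interval of length \(2\sigma^{1/m}N\).
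\end{proof}

\section{The position of the third row}\label{third}
In Sections~\ref{third}--\ref{local} we take \(n=3\). Rows are called \(x,y,z\), subscripts on them denote coordinates unless stated otherwise, and \([x,y,z]\) is their determinant. For a primitive pair \((x,y)\) put \(\nu=x\times y\). Every completion has the form
\begin{equation}\label{theta}
 z=\theta_1x+\theta_2y+\nu/|\nu|^2.
\end{equation}
As \(z\) runs over the completions, \((\theta_1,\theta_2)\) runs over one class \(\theta(x,y)\in\R^2/\Z^2\).

\subsection{A bilinear form to a factorable modulus}
Write \(K_q(c;u)=e(c\bar u/q)\) if \((u,q)=1\), where \(u\bar u\equiv1\bmod q\), and \(K_q(c;u)=0\) otherwise.

\begin{lem}[Removing a factor of the modulus]\label{vdc}
Let \(q=q_1q_2\) with \((q_1,q_2)=1\) and \(q_2\le N\). Suppose that \(q_1\) is squarefree and coprime to \(c\alpha\beta\). For \(1\)-bounded \(F,G\) and any integer \(u\),
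\[
 \sum_{|s|,|t|\le N}F(s)G(t)K_q(c;u+\alpha s+\beta t)
 \ll q^{o(1)}N^2\Big(\frac{q_2^{1/2}}{N^{1/2}}+\frac{q_1^{1/4}}{N^{1/2}}+\frac1{q_1^{1/4}}\Big).
\]
\end{lem}
\begin{proof}
We have \(K_q(c;\cdot)=K_{q_1}(c\bar q_2;\cdot)K_{q_2}(c\bar q_1;\cdot)\). Restrict \(t\) to one class modulo \(q_2\), which leaves \(O(J)\) values with \(J=N/q_2\). The second factor now depends only on \(s\). By Cauchy--Schwarz the square of the restricted sum is
\[
 \ll N\sum_{t,t'}\Big|\sum_{|s|\le N}K_{q_1}(c\bar q_2;u+\alpha s+\beta t)\,
       \overline{K_{q_1}(c\bar q_2;u+\alpha s+\beta t')}\Big|.
\]
The diagonal contributes \(O(JN^2)\). For \(t\ne t'\), complete the inner sum modulo \(q_1\), at the cost of a factor \(O(N/q_1+\log2q_1)\). Up to a phase, the complete sum is a product over \(p\mid q_1\) of sums
\[
 \sum_{v\not\equiv0,-b\ (p)}e\Big(\frac{c'(\bar v-\overline{v+b})+hv}{p}\Big),\qquad b=\beta(t'-t),\quad p\nmid c'.
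\]
If \(p\nmid b\), the rational function has simple poles at \(0\) and \(-b\), and Weil's bound \cite{Bombieri} gives \(O(\sqrt p)\). Otherwise we use the bound \(p\). The inner sum is thus
\[
 \ll q^{o(1)}\big(q_1^{1/2}+Nq_1^{-1/2}\big)\,(t-t',q_1)^{1/2}.
\]
Since \((q_1,q_2)=1\), the gcd factor has sum \(O(q^{o(1)}J^2)\) over \(t\ne t'\). Take square roots and sum over the \(q_2\) classes.
\end{proof}

\subsection{Two arbitrary weights}
\begin{prop}[Cancellation in the third row]\label{bilinear}
There is an absolute \(\delta_0>0\) with the following property. Let \(0\le a<d\) be integers, let \(0\ne m\in\Z^2\), and let \(f,g\) be \(1\)-bounded and supported in \(B_N\). Then
\[
 \sum_{(x,y)\ {\rm primitive}}f(x)\,g(ax+dy)\,e\big(m\cdot\theta(x,y)\big)\ll d\,|m|\,N^{6-\delta_0}.
\]
\end{prop}
\begin{proof}
Only \(x,y\in B_N\) occur. Put \(E=\lfloor N^{1/1000}\rfloor\). In view of the trivial bound \(O(N^6)\), we may assume that \(N\) is large and \(d,|m|\le E\). It suffices to save a fixed power of \(N\) in this range.

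\stage{Planting a prime factor}
For \(1\le j\le E\) put \(e_j=(j,0,1)\) and \(q_j=[x,y,e_j]=j\nu_1+\nu_3\). Let \(r\) run over the primes in \((N^{1/3},2N^{1/3}]\). The density \(\pi_r\asymp1/r\) of the condition \(r\mid q_j\) in \((\Z/r)^6\) does not depend on \(j\). Put
\[
 \Pi=\sum_r\pi_r\asymp\frac1{\log N},\qquad n_j=\#\{r:r\mid q_j\},\qquad
 \Omega(x,y)=\frac1{E\Pi}\sum_{j\le E}n_j .
\]
Let \(h_{j,r}=\mathbf1_{r\mid q_j}-\pi_r\), and consider the sum of \(h_{j,r}h_{j',r'}\) over \(B_N^2\).

If \(r\ne r'\), this product has mean zero and mean modulus \(O(1/rr')\) modulo \(rr'\). The residue classes are equally filled up to a factor \(1+O(rr'/N)\), so the sum is \(O(N^5)\). If \(r=r'\) and \(j\ne j'\), then \(r\) divides both \(q_j\) and \(q_{j'}\) only when it divides \(\nu_1\) and \(\nu_3\). This has density \(O(r^{-2})\), and the sum is \(O(N^6/r^2)\). If \(r=r'\) and \(j=j'\), the sum is \(O(N^6/r)\). Hence
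\[
 \sum_{x,y\in B_N}(\Omega(x,y)-1)^2\ll N^6(\log N)/E .
\]
By Cauchy--Schwarz we may insert the weight \(\Omega\) into our sum. It is then enough to save a power of \(N\) in the sum with weight \(n_j\), for each fixed \(j\).

\stage{Exceptional minors}
Make the unimodular substitution \(x\mapsto(x_1-jx_3,x_2,x_3)\) in all vectors. It sends \(e_j\) to \((0,0,1)\). In the new coordinates let \(A_i=(x_i,y_i)\in\Z^2\), and let \(A=(A_1,A_2)\). Then \(q:=q_j=\det A\), so \(n_j\) depends only on \(A\). The entries of \(A\) are at most \(N_1=2EN\) in modulus, and those of \(A_3\) are at most \(N\).

Put \(Q=N^{1/50}\). Call \(A\) exceptional if one of the following holds:
\begin{itemize}
\item \(|q|\le N^{3/2}\);
\item the squarefull part of \(q\) exceeds \(Q\);
\item for some \(w\in\{m,(d,-a),(0,1)\}\), the integers \(\det(w,A_1)\) and \(\det(w,A_2)\) have a common divisor larger than \(Q\).
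\end{itemize}
By the divisor bound, each value of \(q\), zero included, comes from \(N_1^{2+o(1)}\) matrices at most. The first two conditions therefore hold for \(O(N_1^{4+o(1)}Q^{-1/2})\) matrices. In the third, the pair of integers has size \(O(EN_1)\) and takes each value \(O(N_1^2)\) times, which gives \(O(E^2N_1^4/Q)\) matrices. We have \(n_j\ll1\) if \(q\ne0\), and \(n_j\ll N^{1/3}\) if \(q=0\). The total contribution of the exceptional matrices is thus \(O(N^{6-1/300})\).

\stage{A Kloosterman fraction}
Fix a nonexceptional \(A\) with \(n_j\ge1\) that occurs in a primitive pair. Define \(\theta'\) by \(z=\theta_1'x+\theta_2'y+e_j/q\), in the original coordinates. Comparing with \eqref{theta} and using \(|q|\ll E|\nu|\), we find \(|\theta'-\theta|\ll E^2N/q^2\le E^2N^{-2}\). So we may replace \(\theta\) by \(\theta'\).

In the new coordinates, the integrality of \(z\) says that
\[
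 \theta'\cdot A_1\equiv\theta'\cdot A_2\equiv0,\qquad \theta'\cdot A_3\equiv-1/q\pmod1 .
\]
A pair is primitive exactly when \(A_1,A_2,A_3\) generate \(\Z^2\). Hence there is a surjection \(\phi:\Z^2\to\Z/|q|\) with kernel \(\Z A_1+\Z A_2\), and primitivity means that \(\phi(A_3)\) is a unit. In that case \(\theta'\cdot w\equiv-\phi(w)\overline{\phi(A_3)}/q\) for all \(w\in\Z^2\). Therefore
\[
 \mathbf1_{(x,y)\text{ primitive}}\ e(m\cdot\theta')=K_{|q|}\big(c;\phi(A_3)\big),\qquad c=-\operatorname{sgn}(q)\,\phi(m).
\]
Write \(x_3=s_0+ds\) with \(0\le s_0<d\), and \(y_3=t-as\). Then \(ax_3+dy_3=as_0+dt\). For fixed \(A\) and \(s_0\), the weight \(f(x)\) is a function of \(s\), the weight \(g(ax+dy)\) is a function of \(t\), and \(|s|,|t|\le2N\). Moreover
\[
 \phi(A_3)=\phi(s_0,0)+\alpha s+\beta t,\qquad \alpha=\phi(d,-a),\quad\beta=\phi(0,1).
\]

\stage{The bilinear sum}
If \(h\) divides \(q\) and \(\phi(w)\), then \(w,A_1,A_2\) lie in a subgroup of index \(h\). So \(h\) divides both \(\det(w,A_i)\). It follows that \((c,q)\), \((\alpha,q)\) and \((\beta,q)\) are at most \(Q\).

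Choose one of the primes \(r\) dividing \(q\). Let \(q_2\) be the full part of \(|q|\) at \(r\), at the primes whose square divides \(q\), and at the primes dividing \(c\alpha\beta\). Put \(q_1=|q|/q_2\). Then
\[
 N^{1/3}\le q_2\le2N^{1/3}Q^4,\qquad N\ll q_1\ll E^2N^{5/3}.
\]
Lemma~\ref{vdc} bounds the sum over \(s,t\) by \(O(N^{2-1/13})\). There are \(O(E^5N^4)\) choices of \(A\) and \(s_0\), and the proposition follows.
\end{proof}

For a function \(W\) on \((\R^3)^3\) and independent \(u,v\in\R^3\), put
\[
 W^\flat(u,v)=\int_{\R^2}W(u,v,su+tv)\,ds\,dt .
\]
If \(W\) is \(1\)-bounded and supported in \([-1,1]^9\), then \(W^\flat(u,v)\ll1/|u\times v|\).

\begin{prop}[Integrating out the third row]\label{smooth}
There is an absolute \(\delta\in(0,1)\) with the following property. Let \(K,N\ge1\). Let \(W\) be \(1\)-bounded, \(K\)-Lipschitz and supported in \([-1,1]^9\). Let \(0\le a<d\le K\), and let \(f,g\) be \(1\)-bounded on \(\Z^3\). Then
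\begin{multline*}
 \sum_{(x,y,z)\in\Gamma}f(x)g(ax+dy)\,W\Big(\frac xN,\frac yN,\frac zN\Big)\\
 =\sum_{(x,y)\ {\rm primitive}}f(x)g(ax+dy)\,W^\flat\Big(\frac xN,\frac yN\Big)+O(KN^{6-\delta}).
\end{multline*}
\end{prop}
\begin{proof}
Let \(H=N^{2\delta}\), where \(\delta\) is small. Both sums are \(O(N^6)\) by Lemma~\ref{completions}, so we may assume that \(H\) is large and \(K\le H\). We may also take \(f\) supported in \(B_N\) and \(g\) in \(B_{2dN}\).

Divide the ranges of \(x\) and of \(ax+dy\) into cubes of side \(N/H^6\). This gives \(O(H^{39})\) cells, on each of which \(x/N\) and \(y/N\) vary by \(O(H^{-6})\). Retain a cell if it contains a pair \((x_0,y_0)\in B_N^2\) with \(|x_0\times y_0|\ge N^2/H\). By \eqref{thin}, the other cells contribute \(O(H^{-1/2}N^6)\) to either sum. The retained cells contain \(O(N^6)\) pairs in all.

For a retained cell put \((u,v)=(x_0,y_0)/N\) and
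\[
 \Psi(\theta)=\sum_{c\in\Z^2}W\big(u,v,(\theta_1+c_1)u+(\theta_2+c_2)v\big).
\]
Throughout the cell \(|x\times y|\gg N^2/H\), so only coefficients of size \(O(H)\) can contribute, here or in \eqref{theta}. There are \(O(H^2)\) terms. Each changes by \(O(KH^{-5})\) when we replace \((u,v)\) by \((x,y)/N\) and restore the last term of \eqref{theta}. Thus
\[
 \sum_{z:\,[x,y,z]=1}W\Big(\frac xN,\frac yN,\frac zN\Big)=\Psi(\theta(x,y))+O(H^{-2}),\qquad
 W^\flat\Big(\frac xN,\frac yN\Big)=\int_{\R^2/\Z^2}\Psi+O(H^{-2}).
\]
The function \(\Psi\) is \(O(H^2)\) and has Lipschitz constant \(O(H^3)\). Its Fej\'er mean of degree \(\lfloor H^5\rfloor\) approximates it within \(O(1/H)\) and has constant term \(\int\Psi\). Absorb the indicator of the cell into \(f\) and \(g\), and apply Proposition~\ref{bilinear}, at scale \(2dN\), to each nonzero frequency. The total error is \(O(H^{-1/2}N^6+H^CN^{6-\delta_0})\) with \(C\) absolute. This is \(O(N^{6-\delta})\) for small \(\delta\).
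\end{proof}

\section{Rectangles in the table of bases}\label{rect}
Let \(S\ge2\), \(L=\#B_S\asymp S^3\) and \(\epsilon=S^{-\delta/400}\), with \(\delta\) from Proposition~\ref{smooth}. Define
\[
 \T=\{(x,y,z)\in\G_S:\ |x\times y|,\ |y\times z|,\ |z\times x|\ge\epsilon S^2\}.
\]
By Lemma~\ref{completions},
\begin{equation}\label{discard}
 \#(\G_S\setminus\T)\ll\epsilon^{1/2}S^6,
\end{equation}
and any two members of a triple in \(\T\) determine the third in at most \(D\) ways, where \(D\asymp1/\epsilon\).

In this section \(z_1,\ldots,z_4\) denote vectors. A \emph{rectangle with labels} \(\mathbf z=(z_1,z_2,z_3,z_4)\) is a quadruple \((x,x',y,y')\) such that
\[
 (x,y,z_1),\quad(x,y',z_2),\quad(x',y,z_3),\quad(x',y',z_4)\ \in\T .
\]
Let \(w(\mathbf z)\) be their number. For the table of a group of order \(L\), three labels determine the fourth and the analogous sum \(\sum w(\mathbf z)^2\) equals \(L^5\).

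\begin{prop}[The table of bases is far from a group]\label{octa}
We have \(\sum_{\mathbf z}w(\mathbf z)^2\ll\epsilon L^5\).
\end{prop}
\begin{proof}
We may assume that \(S\) is large. Given \(z_1,z_2,z_3\), choosing \(x\) and then \(y,y',x',z_4\) shows that \(\sum_{z_4}w(\mathbf z)\le LD^4\). Let \(\zeta=\zeta(z_1,z_2,z_3)\) be a value of \(z_4\) maximizing \(w\). Then
\begin{equation}\label{maxlabel}
 \sum_{\mathbf z}w(\mathbf z)^2\le LD^4\sum_{z_1,z_2,z_3}w(z_1,z_2,z_3,\zeta).
\end{equation}
Put \(\sigma=\epsilon^{24}\) and \(\rho=\epsilon^{56}\).

\stage{Nearly coplanar corners}
First count the rectangles in the last sum with \(|[y,y',z_3]|\le\sigma S^3\). By Lemma~\ref{smalldet} there are \(O(\sigma^{1/3}L^3)\) choices of \((y,y',z_3)\). There are \(L\) choices of \(x\), and then at most \(D^3\) choices of \(z_1,z_2,x'\). The total is \(O(\sigma^{1/3}D^3L^4)\).

\stage{Two weights and a thin strip}
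For the other rectangles, fix \(z_1\) and \(z_2\). Divide \([-S,S]^3\) into \(O(\rho^{-3})\) cubes of side at most \(\rho S\). For cubes \(I,J\) define
\[
 \begin{aligned}
 f_I(y)&=D^{-2}\,\#\{(x,y'):\ y'\in I,\ (x,y,z_1),(x,y',z_2)\in\T\},\\
 g_J(z_3)&=\mathbf1\{z_3\in B_S,\ \zeta(z_1,z_2,z_3)\in J\}.
 \end{aligned}
\]
These satisfy \(\sum_If_I\le1\) and \(\sum_Jg_J\le1\). Put \(N=2S\), and choose points \(Np\in I\) and \(Np'\in J\).

Consider a remaining rectangle with \(y'\in I\) and \(\zeta\in J\). Then \((y,z_3,x')\in\Gamma\). The point \((u,v,v')=(y,z_3,x')/N\) lies in \([-\frac12,\frac12]^9\), and
\[
 |[u,v,p]|\ge\sigma/10,\qquad |[v',p,p']|\le C_0\rho,\qquad |p\times p'|\ge\epsilon/5,
\]
with \(C_0\) absolute. The last two inequalities come from \((x',y',\zeta)\in\T\). Ignore the pairs \(I,J\) for which the third fails. For the others choose \(W_{IJ}\), with values in \([0,1]\) and Lipschitz constant \(O(1/\rho)\), equal to one on the set just described. Take it supported where
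\[
 (u,v,v')\in[-1,1]^9,\qquad|[u,v,p]|\ge\sigma/20,\qquad|[v',p,p']|\le2C_0\rho .
\]
The number of remaining rectangles for our \(z_1,z_2\) is at most
\begin{equation}\label{strip}
 D^2\sum_{I,J}\ \sum_{(y,z_3,x')\in\Gamma}f_I(y)\,g_J(z_3)\,W_{IJ}\Big(\frac yN,\frac{z_3}N,\frac{x'}N\Big).
\end{equation}

\stage{The area of the strip}
If \(W_{IJ}(u,v,su+tv)\ne0\), then \(|u\times v|\gg\sigma\). Hence \(|s|,|t|\ll1/\sigma\), and also
\[
 \big|s[u,p,p']+t[v,p,p']\big|\ll\rho .
\]
The linear relation between four vectors of \(\R^3\), crossed with \(p\), gives
\[
 [u,v,p]\,(p'\times p)=[v,p,p']\,(u\times p)-[u,p,p']\,(v\times p).
\]
The left side has length \(\gg\sigma\epsilon\). So one of the two coefficients \([u,p,p']\), \([v,p,p']\) is \(\gg\sigma\epsilon\) in modulus, and \(W_{IJ}^\flat\ll\rho\sigma^{-2}\epsilon^{-1}\).

Proposition~\ref{smooth}, with \(a=0\) and \(d=1\), now bounds \eqref{strip} by
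\[
 \ll D^2L^2\big(\rho\sigma^{-2}\epsilon^{-1}+\rho^{-7}S^{-\delta}\big).
\]
Sum over \(z_1,z_2\) and return to \eqref{maxlabel}. We obtain
\[
 \sum_{\mathbf z}w(\mathbf z)^2\ll L^5\big(\epsilon^{-7}\sigma^{1/3}+\epsilon^{-7}\rho\sigma^{-2}+\epsilon^{-6}\rho^{-7}S^{-\delta}\big)\ll\epsilon L^5.\qedhere
\]
\end{proof}

\section{From a small box to a large box}\label{local}
For \(F:\Z^3\to\C\) put
\[
 \N_S(F)=\sup_{F_1,F_2}\Big|\sum_{(x,y,z)\in\G_S}F_1(x)F_2(y)F(z)\Big|,
\]
where \(F_1,F_2\) are \(1\)-bounded. For \(\gamma\in\Gamma\) write \(f_\gamma(z)=f(z\gamma)\). We first bound \(\N_S(f_\gamma)\) on average over \(\gamma\). We then show that this average controls the sum in Theorem~\ref{inverse}.

\subsection{Pair correlations under a random change of basis}
Let \(V(X)=\max(0,\min(1,2-\|X\|))\). This function is Lipschitz and has convex superlevel sets.

\begin{lem}[Two vectors decorrelate]\label{pairs}
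There is an absolute \(C_1\ge1\) with the following property. Let \(S\ge2\) and \(R\ge S^{C_1}\). Let \(f\) be \(1\)-bounded and finitely supported, with \(\|f\|_*\le S^{-C_1}R^3\). If \(z,z'\in B_S\) are primitive and \(z'\ne\pm z\), then
\[
 \sum_{\gamma\in\Gamma}V(\gamma/R)\,f_\gamma(z)\overline{f_\gamma(z')}\ll S^{-2}R^6 .
\]
\end{lem}
\begin{proof}
\stage{An adapted basis}
Extend \(z\) to a basis \(z,z''\) of the integral points in the plane of \(z,z'\). We can arrange that \(z'=az+dz''\) with \(0\le a<d\). Then \((a,d)=1\), \(d\ll S^2\) and \(|z''|\ll S\). A completion reduced modulo \(z,z''\) gives \(\gamma_0\in\Gamma\) with first rows \(z,z''\) and \(\|\gamma_0\|\ll S\).

Put \(N=6\|\gamma_0\|R\) and \(W(Y)=V(N\gamma_0^{-1}Y/R)\). Then \(W\) is supported in \([-1,1]^9\) and has Lipschitz constant \(O(S^3)\). Let \(x,y\) be the first two rows of \(\gamma_0\gamma\). By Proposition~\ref{smooth}, our sum is \(O(S^3N^{6-\delta})\) plus
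\[
 \mathcal M=\sum_{(x,y)\ {\rm primitive}}f(x)\overline{f(ax+dy)}\int_{\R^2}W\Big(\frac xN,\frac yN,\frac{sx+ty}N\Big)\,ds\,dt .
\]
Let \(H=S^{16}\). The range \(\max(|s|,|t|)>H\) involves only pairs with \(|x\times y|\ll N^2/H\). By \eqref{thin} it contributes \(O(H^{-1/2}N^6)\).

\stage{Summing over one vector}
Fix \(s,t\) and the vector \(v=ax+dy\), which is primitive and lies in \(B_{2dN}\). Write \(W\) as an average of indicators of its superlevel sets. What remains is the sum of \(f(x)\) over a convex progression in \(B_N\), which includes the condition \(ax\equiv v\bmod d\), restricted to those \(x\) for which \((x\times v)/d\) is primitive. For \(x\times v\ne0\), detect this restriction by \(\sum_{dh\mid x\times v}\mu(h)\).

Each term with \(h\le H^3\) is a sum over a convex progression, apart from the \(O(N)\) points on the line through \(v\). These terms give \(O(H^3(\|f\|_*+N))\).

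For \(h>H^3\), the vector \((x\times v)/h\) is a nonzero point of length \(O(N|v|/h)\) in the plane lattice \(v^\perp\cap\Z^3\). This lattice has covolume \(|v|\) and minimum at least one. So there are \(O(N^2|v|/h^2+N|v|/h)\) such points, and none unless \(h\ll N|v|\). Each comes from \(O(dN/|v|)\) vectors \(x\in B_N\). These terms give \(O(dN^3H^{-3}+dN^2\log N)\). Altogether,
\[
 \mathcal M\ll H^{-1/2}N^6+H^2(dN)^3\big(H^3\|f\|_*+H^3N+dN^3H^{-3}+dN^2\log N\big).
\]
Since \(R\le N\ll SR\) and \(d\ll S^2\), all the errors are \(O(S^{-2}R^6)\) when \(C_1\) is large.
\end{proof}

\begin{prop}[The small box, on average]\label{average}
There is an absolute \(c_1\in(0,1)\) such that, for \(S,R,f\) as in Lemma~\ref{pairs},
\[
 \sum_{\gamma\in\G_R}\N_S(f_\gamma)\ll S^{6-c_1}R^6 .
\]
\end{prop}
\begin{proof}
Keep the notation of Section~\ref{rect}. Give \(\gamma\) the weight \(m_\gamma=R^{-6}V(\gamma/R)\). The total weight is \(O(1)\). Let \(A_\gamma\) be the \(L\times L\) matrix with entries
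\[
 A_\gamma(x,y)=\sum_{z:\,(x,y,z)\in\T}f_\gamma(z).
\]
By \eqref{discard}, \(\N_S(f_\gamma)\le L\|A_\gamma\|_{\rm op}+O(\epsilon^{1/2}L^2)\). Also
\[
 \|A_\gamma\|_{\rm op}^4\le\tr(A_\gamma A_\gamma^*)^2=\sum_{\mathbf z}w(\mathbf z)\Phi_\gamma(\mathbf z),\qquad
 \Phi_\gamma(\mathbf z)=f_\gamma(z_1)\overline{f_\gamma(z_2)}\,\overline{f_\gamma(z_3)}f_\gamma(z_4).
\]
All labels are primitive vectors of \(B_S\), and we restrict the following sums to such vectors. Expanding the squares twice gives
\[
 \begin{aligned}
 \sum_{\mathbf z}\Big|\sum_\gamma m_\gamma\Phi_\gamma(\mathbf z)\Big|^2
 &=\sum_{\gamma,\gamma'}m_\gamma m_{\gamma'}\Big|\sum_zf_\gamma(z)\overline{f_{\gamma'}(z)}\Big|^4\\
 &\le L^2\sum_{\gamma,\gamma'}m_\gamma m_{\gamma'}\Big|\sum_zf_\gamma(z)\overline{f_{\gamma'}(z)}\Big|^2
 =L^2\sum_{z,z'}\Big|\sum_\gamma m_\gamma f_\gamma(z)\overline{f_\gamma(z')}\Big|^2 .
 \end{aligned}
\]
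The pairs \(z'=\pm z\) contribute \(O(L)\) to the last sum. By Lemma~\ref{pairs} the others contribute \(O(L^2S^{-4})=O(L)\). Cauchy--Schwarz and Proposition~\ref{octa} now yield
\[
 \sum_\gamma m_\gamma\|A_\gamma\|_{\rm op}^4\ll(\epsilon L^5)^{1/2}(L^3)^{1/2}=\epsilon^{1/2}L^4 .
\]
By H\"older's inequality, \(\sum_\gamma m_\gamma\N_S(f_\gamma)\ll\epsilon^{1/8}L^2\). Take \(c_1=\delta/3200\).
\end{proof}

\subsection{Covering the bases by slabs}
From here on, \(\epsilon\) is a free parameter.

\begin{prop}[Localization]\label{slabs}
Let \(1\le U\le T\) and \(1/T\le\epsilon\le1\). For a suitable absolute \(C\ge2\), put \(S=C\epsilon^{-25}U\) and \(R=C\epsilon^{-13}T/U\). If \(f_1,f_2,f\) are \(1\)-bounded and supported in \(B_T\), then
\[
 \sum_{(x,y,z)\in\Gamma}f_1(x)f_2(y)f(z)\ll\epsilon^{1/6}T^6+\epsilon^{-42}\sum_{\gamma\in\G_R}\N_S(f_\gamma).
\]
\end{prop}
\begin{proof}
\stage{An exact average over slabs}
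Put \(\Delta(x,y)=x_1y_2-x_2y_1\). Divide \([-T,T]^3\) into \(O(\epsilon^{-3})\) cubes of side at most \(\epsilon T\). Retain a pair of cubes \(I,J\) if \(|\Delta|\ge\epsilon T^2\) throughout \(I\times J\). On the other pairs \(|\Delta|\ll\epsilon T^2\), so they contribute \(O(\epsilon^{1/6}T^6)\) by Lemmas~\ref{completions} and \ref{smalldet}.

Fix a retained pair. On it \(\Delta\) has constant sign. Put \(\tau=U^3/T^2\), and for \(\xi\in\R^2\) let \(\ell_\xi(u)=\xi_1u_1+\xi_2u_2+u_3\). For \(x\in I\) and \(y\in J\),
\[
 1=\pm\frac{x_1y_2-x_2y_1}{4\tau^2}\int_{\R^2}\mathbf1_{|\ell_\xi(x)|\le\tau}\,\mathbf1_{|\ell_\xi(y)|\le\tau}\,d\xi .
\]
By Cramer's rule only \(|\xi|\ll1/\epsilon\) occurs. For each \(\xi\), the right side is a sum of two products of a function of \(x\) and a function of \(y\). The contribution of \(I\times J\) is therefore
\begin{equation}\label{slabint}
 \ll\frac{T^2}{\tau^2}\int_{|\xi|\ll1/\epsilon}\mathcal M(\xi)\,d\xi,\qquad
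 \mathcal M(\xi)=\sup_{F_1,F_2}\Big|\sum_{(x,y,z)\in\Gamma}F_1(x)F_2(y)f(z)\Big|.
\end{equation}
Here \(F_1,F_2\) are \(1\)-bounded and supported in the parts of \(I,J\) where \(|\ell_\xi|\le\tau\).

The third row lies in a slab as well. Indeed
\[
 1=\ell_\xi(x)\Delta(y,z)-\ell_\xi(y)\Delta(x,z)+\ell_\xi(z)\Delta(x,y)
\]
and \(\tau T^2\ge1\). So all three rows of a nonzero term belong to
\[
 \Sigma_\xi=\{u\in B_T:|\ell_\xi(u)|\le5\tau/\epsilon\}.
\]
Put \(R_0=T/U\), and let \(g_\xi\in\SL_3(\R)\) be the map
\[
 u\longmapsto\big(u_1/R_0,\ u_2/R_0,\ R_0^2\,\ell_\xi(u)\big).
\]
It sends \(\Sigma_\xi\) into the cube \([-5U/\epsilon,5U/\epsilon]^3\).

\stage{Slabs with a short vector}
Let \(\kappa=\epsilon^6\). Call \(\xi\) bad if \(\Z^3g_\xi\) has a nonzero vector of length less than \(\kappa\). Such a vector has \(0<\max(|u_1|,|u_2|)<\kappa R_0\), and \(\xi_1u_1+\xi_2u_2\) is within \(\kappa R_0^{-2}\) of an integer. The bad \(\xi\) in our range thus have measure \(O(\kappa^3\epsilon^{-2})\).

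If \(\mathcal M(\xi)\ne0\), then \(\Sigma_\xi\) contains three independent vectors, and so \(\#\Sigma_\xi\ll(U/\epsilon)^3\). A pair in \(I\times J\) has \(O(1/\epsilon)\) completions in \(\G_T\). Hence \(\mathcal M(\xi)\ll\epsilon^{-7}U^6\). As \(T^2\tau^{-2}U^6=T^6\), the bad \(\xi\) contribute \(O(\kappa^3\epsilon^{-9}T^6)\) to \eqref{slabint}. Over all pairs of cubes this is \(O(\epsilon^3T^6)\).

\stage{Straightening the other slabs}
If \(\xi\) is not bad, a reduced basis gives \(\gamma\in\Gamma\) such that \(b=\gamma g_\xi\) satisfies \(\|b\|\ll\kappa^{-2}\). Then \(\|b^{-1}\|\ll\kappa^{-4}\), and
\[
 \|\gamma\|=\|bg_\xi^{-1}\|\ll\kappa^{-2}R_0/\epsilon,\qquad
 |u\gamma^{-1}|=|ug_\xi b^{-1}|\ll\kappa^{-4}U/\epsilon\quad(u\in\Sigma_\xi).
\]
So \(\gamma\in\G_R\) and \(\Sigma_\xi\subseteq B_S\gamma\). It follows that \(\mathcal M(\xi)\le\N_S(f_\gamma)\).

It remains to bound the measure of the \(\xi\) that can give one \(\gamma\). Since \(\det b=1\), some minor of the first two columns of \(b\) is \(\gg\kappa^2\) in modulus. Thus two rows \(u,u'\) of \(\gamma\) have \(|\Delta(u,u')|\gg\kappa^2R_0^2\). The third column of \(b\) gives \(|\ell_\xi(u)|,|\ell_\xi(u')|\ll\kappa^{-2}R_0^{-2}\). These conditions confine \(\xi\) to a parallelogram of area \(O(\kappa^{-6}R_0^{-6})\).

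Since \(T^2\tau^{-2}R_0^{-6}=1\), the remaining part of \eqref{slabint} is \(O(\kappa^{-6}\sum_{\gamma\in\G_R}\N_S(f_\gamma))\). Sum over the \(O(\epsilon^{-6})\) pairs of cubes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inverse} for \(n=3\) and \(k=1\)]
After a cyclic permutation of the rows, \(\|f_3\|_*\le\eta T^3\). Put
\[
 U=\eta^{-1/(2C_1+3)},\qquad \epsilon=U^{-c_1/300},
\]
and take \(S,R\) from Proposition~\ref{slabs}. If \(U\) is bounded, the assertion follows from Lemma~\ref{completions}. Otherwise \(U\le S\le U^2\). Since \(T\ge1/\eta\),
\[
 R\ge T/U\ge S^{C_1},\qquad \|f_3\|_*\le\eta U^3R^3\le S^{-C_1}R^3 .
\]
So Proposition~\ref{average} applies to \(f_3\). As \(RS\ll\epsilon^{-38}T\), the sum is
\[
 \ll\big(\epsilon^{1/6}+\epsilon^{-270}U^{-c_1}\big)T^6\ll\epsilon^{1/6}T^6 .
\]
The factor \(\epsilon^{1/6}\) is a fixed positive power of \(\eta\).
\end{proof}

\section{Higher dimension and other determinants}\label{higher}
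Convex progressions are preserved by images under injective integral linear maps, and by preimages under arbitrary integral linear maps. So if \(M\) is a nonsingular integral matrix and \(\pi:\Z^n\to\Z^{n-1}\) is linear, then
\begin{equation}\label{functorial}
 \|f(\,\cdot\,M)\|_*\le\|f\|_*,\qquad\|\pi_*f\|_*\le\|f\|_*,
\end{equation}
where \(\pi_*f\) is the sum of \(f\) along the fibers of \(\pi\).

\begin{proof}[Proof of Theorem~\ref{inverse}]
\stage{Determinant one}
We argue by induction, and let \(n\ge4\). After an even permutation of the rows, the function in the hypothesis is not \(f_n\). Let \(0<\epsilon\le1\). Call a primitive last row \(z\in B_T\) good if \(|z|\ge\epsilon T\) and \(z^\perp\cap\Z^n\) has no nonzero vector shorter than \(\epsilon T^{1/(n-1)}\).

A primitive \(\ell\) with \(|\ell|\le T\) is orthogonal to \(O(T^{n-1}/|\ell|)\) vectors of \(B_T\). Summing over the short \(\ell\) shows that \(O(\epsilon^{n-1}T^n)\) primitive vectors are not good. By \eqref{onerow} they contribute \(O(\epsilon^{1/2}T^{n^2-n})\).

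For a good \(z\), the lattice \(z^\perp\cap\Z^n\) has covolume \(|z|\ll T\). It therefore has a basis \(\ell_1,\ldots,\ell_{n-1}\) with \(|\ell_j|\ll\epsilon^{2-n}T^{1/(n-1)}\). The map \(\pi(x)=(x\cdot\ell_j)_j\) is onto \(\Z^{n-1}\) and has kernel \(\Z z\). After changing the sign of \(\ell_1\) if necessary,
\[
 \det(x_1,\ldots,x_{n-1},z)=\det(\pi x_1,\ldots,\pi x_{n-1}).
\]
For a suitable \(C\ge1\), the image \(\pi(B_T)\) lies in the box of size \(N=C\epsilon^{2-n}T^{n/(n-1)}\), and each fiber has at most \(C/\epsilon\) points in \(B_T\). The functions \((\epsilon/C)\pi_*f_i\) are thus \(1\)-bounded. By \eqref{functorial}, one of them has norm at most \(\eta T^n\le\eta N^{n-1}\). Also \(\eta\ge1/N\).

The inductive hypothesis, with exponent \(c'\), bounds the sum over the first \(n-1\) rows by
\[
 \ll\epsilon^{1-n}\eta^{c'}N^{(n-1)(n-2)}\ll\epsilon^{-n^3}\eta^{c'}T^{n(n-2)}.
\]
Sum over the \(O(T^n)\) good rows, and take \(\epsilon=\eta^{c'/(2n^3)}\).

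\stage{Any nonzero determinant}
On a coset \(\Gamma M\), replace \(f_i\) by \(f_i(\,\cdot\,M)\). These functions are supported in a box of size \(O_k(T)\). By \eqref{functorial} the case of determinant one applies to each of the finitely many cosets.
\end{proof}

A convex progression meets a line parallel to a coordinate axis in an arithmetic progression. So if \(f(x)=\prod_bu_b(x_b)\) on \(B_T\), with \(1\)-bounded factors, then for each \(b\)
\begin{equation}\label{slice}
 \|f\|_*\le(2T+1)^{n-1}\max_{P\subseteq[-T,T]}\Big|\sum_{m\in P}u_b(m)\Big|,
\end{equation}
where \(P\) runs over arithmetic progressions. Together with Theorem~\ref{inverse}, this proves Corollary~\ref{entries}.

\section{Prime entries and the arithmetic constant}\label{primes}
In this section implied constants may also depend on \(k\), \(\lambda\) and \(\I\).

\subsection{Counting in congruence classes}
\begin{lem}[The real density]\label{real}
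Uniformly in \(t\), the cube \([-3,3]^{n\times n}\) has \(\omega_t\)-measure \(O(1)\). The part of it where a given entry lies in an interval of length \(\epsilon\) has measure \(O(\epsilon^{1/3})\). For a product of intervals \(\I'\subseteq[-2,2]^{n\times n}\) and \(|t|\le1\),
\[
 \omega_t(\I')=\omega_0(\I')+O(|t|^{1/6}).
\]
\end{lem}
\begin{proof}
Write a matrix as \((W,x)\), where \(x\) is the last row. Then \(\omega_t\) is \(dW/|\nu(W)|\) times Lebesgue measure on the hyperplane \(\nu(W)\cdot x=t\). The length \(|\nu(W)|\) is the product of the distances from each row of \(W\) to the span of the earlier rows. These spans have codimension at least two, so \(|\nu|^{-3/2}\) is locally integrable. H\"older's inequality gives the first two assertions for an entry of \(W\). An even permutation of the rows gives them for every entry.

The translation \(x\mapsto x+t\nu/|\nu|^2\) carries \(\omega_0\) to \(\omega_t\). The frames with \(|\nu|\le|t|^{1/2}\) contribute \(O(|t|^{1/4})\) to the measure of \(\I'\). For the others, \(x\) moves by at most \(|t|^{1/2}\), and the second assertion bounds the effect by \(O(|t|^{1/6})\).
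\end{proof}

We use a theorem of Gorodnik and Nevo \cite[Theorem 1.9, Corollary 1.13 and Section 5]{GN}; the case of norm balls is \cite[Theorem 3.2]{NS}. Let \(G=\SL_n(\R)\) with \(n\ge3\), let \(\mathcal O_\epsilon\) be a Riemannian ball of radius \(\epsilon\) about the identity, and let \(\Gamma(q)\) be the principal congruence subgroup. Suppose that bounded Borel sets \(\Omega_T\subset G\) have volume tending to infinity and satisfy
\begin{equation}\label{wellround}
 \vol(\mathcal O_\epsilon\Omega_T\mathcal O_\epsilon)\le(1+C\epsilon^a)\vol\Big(\bigcap_{u,v\in\mathcal O_\epsilon}u\Omega_Tv\Big)
\end{equation}
for some \(a>0\), all small \(\epsilon\) and all large \(T\). Then there is \(\delta'>0\) such that, uniformly in \(q\ge1\) and \(\gamma_0\in\Gamma\),
\[
 \#\big(\Omega_T\cap\gamma_0\Gamma(q)\big)=\frac{\vol\Omega_T}{\vol(G/\Gamma(q))}+O\big((\vol\Omega_T)^{1-\delta'}\big).
\]
We take \(\omega_1\) as Haar measure. Then \(\vol(G/\Gamma)=\zeta(2)\cdots\zeta(n)\) \cite{Siegel}.

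\begin{lem}[One coset in an entry box]\label{coset}
Let \(M\in M_n(\Z)\) have determinant \(k\). There is \(\delta_1>0\) such that, uniformly in \(q\) and \(\gamma_0\),
\[
 \#\{\gamma\in\gamma_0\Gamma(q):\gamma M\in T\I\}
 =\frac{|k|^{1-n}\,\omega_0(\I)}{\zeta(2)\cdots\zeta(n)}\,\frac{T^{n^2-n}}{\#\SL_n(\Z/q)}+O(T^{n^2-n-\delta_1}).
\]
\end{lem}
\begin{proof}
Let \(\I'\) be either \([-2,2]^{n\times n}\) or the complement of \(\I\) in that cube. Put \(\Omega_T=\{g\in G:gM\in T\I'\}\). A change of variables and Lemma~\ref{real} give
\[
 \vol\Omega_T=|k|^{1-n}T^{n^2-n}\omega_{k/T^n}(\I')=|k|^{1-n}T^{n^2-n}\big(\omega_0(\I')+O(T^{-n/6})\big),
\]
and \(\omega_0(\I')>0\). If \(g\) lies in the first set in \eqref{wellround} but not in the second, then \(gM/T\) is within \(O(\epsilon)\) of the boundary of \(\I'\). By Lemma~\ref{real}, \eqref{wellround} holds with \(a=1/3\). Apply the theorem to both choices of \(\I'\) and subtract.
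\end{proof}

\subsection{The sieve model}
We need the fundamental lemma of the sieve \cite[Chapter 6]{IK}, in the following form. Suppose that a finite sequence of integers has \(g(h)\mathcal X+r_h\) members divisible by each squarefree \(h\). Suppose that \(g\) is multiplicative, with \(0\le g(p)<1\) and \(g(p)\le\kappa/p+O(p^{-2})\) for a fixed \(\kappa\). Then for \(D\ge Z\ge2\), the number of members with no prime factor below \(Z\) is
\begin{equation}\label{fundamental}
 \mathcal X\prod_{p<Z}(1-g(p))\,\big(1+O(e^{-\log D/\log Z})\big)+O\Big(\sum_{h\le D}\mu(h)^2|r_h|\Big).
\end{equation}
Take \(Z=\exp\sqrt{\log T}\), and put
\[
 \vartheta^\sharp(m)=\prod_{p<Z}(1-1/p)^{-1}\cdot\mathbf1\{m\text{ has no prime factor below }Z\}.
\]
Both \(\vartheta\) and \(\vartheta^\sharp\) are \(O(\log T)\) on \([-T,T]\). For every \(A>0\) and every arithmetic progression \(P\subseteq[-T,T]\),
\begin{equation}\label{SW}
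 \sum_{m\in P}\big(\vartheta(m)-\vartheta^\sharp(m)\big)\ll_AT(\log T)^{-A}.
\end{equation}
This is trivial if the common difference \(q\) exceeds \((\log T)^{A+1}\). Otherwise, suppose that \(P\) is the class \(a\bmod q\) in an interval of length \(Y\). Up to an acceptable error both weights have sum \(\mathbf1_{(a,q)=1}Y/\varphi(q)\). For \(\vartheta\) this is the Siegel--Walfisz theorem, and for \(\vartheta^\sharp\) it is \eqref{fundamental} with \(D=T^{1/2}\).

\begin{proof}[Proof of Theorem~\ref{main}]
\stage{Replacing the primes}
The sum in \eqref{weighted} is a sum over \(Y=X-\lambda I_n\) with \(\det Y=k\), weighted by a product of functions of the entries of \(Y\). Replace \(\vartheta\) by \(\vartheta^\sharp\) in one entry at a time. Divide each weight by a constant times \(\log T\) to make it \(1\)-bounded. By \eqref{SW} and Corollary~\ref{entries}, each replacement changes the sum by
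\[
 O_A\big(T^{n^2-n}(\log T)^{n^2-cA}\big)
\]
for every \(A\). This is acceptable. By \eqref{onerow}, we may also replace the condition \(X\in T\I\) by \(Y\in T\I\), with an error that saves a power of \(T\).

\stage{Sifting a coset}
Fix a coset \(\Gamma M\) of determinant \(k\). We sift the product of the entries of \(\gamma M+\lambda I_n\). For squarefree \(h\), let \(g_M(h)\) be the proportion of \(\gamma\in\SL_n(\Z/h)\) for which this product vanishes. The function \(g_M\) is multiplicative.

For \(p\nmid k\), the matrix \(\gamma M\) is uniform among the matrices of determinant \(k\) modulo \(p\). Since \(n\ge3\), any two of its rows are uniform among independent pairs. So one entry takes a given value with probability \(1/p+O(p^{-2})\), and two entries take given values with probability \(O(p^{-2})\). Hence
\begin{equation}\label{dimension}
 g_M(p)=n^2/p+O(p^{-2}).
\end{equation}
Lemma~\ref{coset} gives \(r_h\ll h^{n^2}T^{n^2-n-\delta_1}\). Apply \eqref{fundamental} with \(D=T^{\delta_1/(2n^2+2)}\). The coset contributes
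\begin{equation}\label{cosetterm}
 \omega_0(\I)\,T^{n^2-n}\,\frac{|k|^{1-n}}{\zeta(2)\cdots\zeta(n)}\prod_p\frac{1-g_M(p)}{(1-1/p)^{n^2}}
 +O\big(T^{n^2-n}e^{-c'\sqrt{\log T}}\big)
\end{equation}
for some \(c'>0\). The product converges absolutely by \eqref{dimension}. If some \(g_M(p)\) equals one, the contribution and the main term both vanish for large \(T\).

\stage{The singular series}
Since \(k\ne0\), the determinant is a submersion near \(\{Y\in M_n(\Z_p):\det Y=k\}\). Thus \((1-1/p)^{n^2}\sigma_p\) is the mass of the part where \(Y+\lambda I_n\) has unit entries, for the \(p\)-adic analogue of \(\omega_k\). This fiber is the union of cosets \(\SL_n(\Z_p)M_p\), one for each row lattice. Each has mass \(|k|_p^{n-1}\prod_{j=2}^n(1-p^{-j})\). Therefore
\[
 \sigma_p=|k|_p^{n-1}\prod_{j=2}^n(1-p^{-j})\ \sum_{M_p}\frac{1-g_{M_p}(p)}{(1-1/p)^{n^2}} .
\]
Sublattices of \(\Z^n\) of index \(|k|\) correspond to tuples of local sublattices. So the sum over \(M\) of the constants in \eqref{cosetterm} is \(\omega_0(\I)\prod_p\sigma_p\). This proves \eqref{weighted}. It also shows that \(\sigma_p=1+O(p^{-2})\), and that \(\sigma_p>0\) exactly when there is a solution with entries in \(\Z_p^\times\).

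Suppose that \(\lambda=0\). If all entries are odd, subtracting the first row from the others shows that \(2^{n-1}\mid k\). For the converse, add \(\operatorname{diag}(0,t_2,\ldots,t_n)\) to the matrix of ones. The determinant is \(t_2\cdots t_n\). For \(p=2\), take \(t_2=\cdots=t_{n-1}=2\) and \(t_n=k/2^{n-2}\), which is even. For odd \(p\), take \(t_2=\cdots=t_{n-1}=1\) and \(t_n=\pm k\), with the sign chosen so that \(1+t_n\) is a unit, and negate a row if necessary. This recovers the criterion of \cite[Theorem 1.4]{NS}.

\stage{Removing the weights}
By \eqref{onerow}, the solutions in \(T\I\) with an entry smaller than \(T(\log T)^{-2n^3}\) in modulus number \(O(T^{n^2-n}(\log T)^{-2n^2})\). They are negligible with or without the weights. On every other prime matrix the weight is \((1+o(1))(\log T)^{n^2}\). This gives \eqref{unweighted} for entry boxes.

The measure \(\omega_0\) is homogeneous of degree \(n^2-n\), so we may rescale \(\Omega\) to lie in the interior of \([-1,1]^{n\times n}\). Since \(\omega_0(\partial\Omega)=0\), it lies between two finite disjoint unions of entry boxes whose measures differ by as little as we wish. This proves \eqref{unweighted}. Homogeneity also shows that the unit sphere of any norm is null, so the formula applies to every norm ball.
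\end{proof}

\end{document}
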